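\documentclass[12pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\var}{\varepsilon}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\eop}{\hfill\rule{0.2cm}{0.2cm}}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\title{Type I singularities on the axis for the 3D axisymmetric Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We construct a finite energy axisymmetric solution of the unforced 3D Euler equations which becomes singular at a single point of the symmetry axis, at the Type I rate $\|\omega(t)\|_{L^\infty}\asymp (t_*-t)^{-1}$. The initial velocity has compact support, is smooth away from one point, and belongs to $B^{5/2}_{2,1}(\R^3)$. Flows without swirl are globally regular in this space, so the singularity is caused by the swirl. Off the axis such a rate is excluded by a theorem of Chae and Wolf. We also remove, up to the axis, the Type I singularities of $W^{2,q}$ solutions for which two components of the vorticity have a small Type I constant.

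\noindent{\bf keywords:} Euler equations, axisymmetric solution, Type I blow-up, centrifugal instability
\end{abstract}

\section{Introduction}

We study the Euler equations
\begin{equation}\label{euler}
\partial_t v+(v\cdot\nabla)v=-\nabla p,\qquad \nabla\cdot v=0,\qquad v(\cdot,-1)=v_0
\end{equation}
in $\R^3\times(-1,0)$, where $t_*=0$ is the possible blow-up time. This problem is locally well posed in $W^{2,q}$, $3<q<\infty$ \cite{kp}, and in the Besov space $B^{5/2}_{2,1}$ \cite{chae}, \cite[Chapter 7]{bcd}. In both spaces the solution continues as long as $\int\|\nabla v\|_{L^\infty}dt$ is finite. The second space is the endpoint of the classical Sobolev theory: $H^s\subset B^{5/2}_{2,1}\subset W^{2,3}\cap C^1$ for $s>5/2$. Let $\omega=\nabla\times v$. A singularity is of Type I if $|t|\,\|\omega(t)\|_{L^\infty}$ stays bounded, and of Type II otherwise. Type I is the borderline rate in the Beale-Kato-Majda criterion \cite{bkm}.

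A solution is axisymmetric if $v=v^re_r+v^\theta e_\theta+v^3e_3$, with components depending only on $r=(x_1^2+x_2^2)^{1/2}$, $x_3$ and $t$. Put $\tilde v=v^re_r+v^3e_3$, $\tilde\omega=\omega^re_r+\omega^3e_3$ and $D_t=\partial_t+\tilde v\cdot\nabla$. Then
\begin{equation}\label{axi}
D_t(rv^\theta)=0,\qquad D_t\frac{\omega^\theta}{r}=-2\frac{v^\theta}{r}\,\frac{\omega^r}{r},\qquad D_t\frac{\omega^r}{r}=\tilde\omega\cdot\nabla\frac{v^r}{r}.
\end{equation}

Chae and Wolf \cite{cw} proved that an axisymmetric $W^{2,q}$ solution of finite energy remains regular in a ball $B$ away from the axis if $\int|t|\,\|\omega(t)\|_{L^\infty(B)}dt<\infty$. Hence a singularity with rate $|t|^{-\gamma}$, $1\le\gamma<2$, has to lie on the axis. For the axisymmetric Navier-Stokes equations, Type I singularities (in the sense appropriate there) are impossible on the axis as well \cite{csty,knss}. This leads to the question whether the axis can carry a Type I singularity of the Euler equations.

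The known singularities fall into two groups. Those on the axis go back to Elgindi \cite{elg}; see also \cite{egm,cmz} and, for the whole range $C^{1,\alpha}$, $\alpha<1/3$, \cite{shk,chen,swzz,bc}. They need no swirl. Instead they rely on data so rough near the axis that $\omega^\theta/r$ is not in the Lorentz space $L^{3,1}$. This is unavoidable without swirl \cite{dan}. In particular, Abidi, Hmidi and Keraani \cite{ahk} showed that every axisymmetric $v_0\in B^{5/2}_{2,1}$ without swirl generates a global solution.

The singularities caused by the swirl lie on circles away from the axis. They were obtained at a boundary by Chen and Hou \cite{ch}, for H\"older data by Elgindi and Pasqualotto \cite{ep}, and for smooth data with a smooth force by Alp\"oge and Buckmaster \cite{ab}. After the non-axisymmetric construction \cite{oai}, the force was removed by Shao, Wei and Zhang \cite{swz} and by Bang, Cheskidov and Hou \cite{bch}. As noted in \cite{ep}, the centrifugal instability does not seem to be available at the axis, where $(rv^\theta)^2$ must increase with $r$.

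Our main theorem shows that the swirl can nevertheless create a singularity on the axis, and that it can do so at the Type I rate.

\begin{thm}\label{thm1}
There exists an axisymmetric divergence free $v_0\in B^{5/2}_{2,1}(\R^3)$, with compact support and smooth in $\R^3\setminus\{0\}$, such that the solution of \eqref{euler} belongs to $C([-1,0);B^{5/2}_{2,1})$ and has the following properties.
\begin{itemize}
\item[(i)] $\|\nabla v(t)\|_{L^\infty}\le C|t|^{-1}$ for $-1\le t<0$.
\item[(ii)] $\partial_3v_3(0,t)\ge c|t|^{-1}$ and $\|\omega(t)\|_{L^\infty}\ge c|t|^{-1}$ for $t$ close to $0$, with $c>0$.
\item[(iii)] $\nabla v$ extends to a bounded continuous function on $\{|x|\ge r_0\}\times[-1,0]$ for every $r_0>0$.
\end{itemize}
\end{thm}

\begin{rem}
To our knowledge this is the first singularity on the axis in a class in which all flows without swirl are global. It shows that the Navier-Stokes theorems \cite{csty,knss} have no counterpart for \eqref{euler} in $B^{5/2}_{2,1}$.
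\end{rem}

\begin{rem}
The theorem falls short of smooth data. We have $\nabla^2v_0\in L^{3,1}$, which is the endpoint of the class used in \cite{cw}, but we do not obtain $v_0\in W^{2,q}$ for any $q>3$. Whether such solutions can become singular on the axis remains open.
\end{rem}

In the class of \cite{cw} we prove a result in the opposite direction. It holds up to the axis and requires nothing of $\omega^\theta$ or $v^r$.

\begin{thm}\label{thm2}
Let $3<q<\infty$. There is $c_q>0$ with the following property. If $v\in C([-1,0);W^{2,q}(\R^3))\cap L^\infty(-1,0;L^2(\R^3))$ is an axisymmetric solution of \eqref{euler} and
\begin{equation}\label{crit}
\int_{-1}^0\exp\Big(c_q\int_{-1}^t\|\tilde\omega(t')\|_{L^\infty}dt'\Big)dt<\infty,
\end{equation}
then $v\in C([-1,0];W^{2,q})$. In particular, this holds if $\limsup_{t\to0}|t|\,\|\tilde\omega(t)\|_{L^\infty}<1/c_q$.
\end{thm}

The solution of Theorem \ref{thm1} consists of infinitely many nested tubes of swirl around the axis. Each tube is stretched by the strain of the larger ones, and then adds to the strain felt by the smaller ones. Such a stacking of scales was used without swirl in \cite{cmz}; compare also \cite{elg,bl}. Without swirl, a layer which is to be active at time $t$ must already have $\|\omega^\theta/r\|_{L^3}\gtrsim|t|^{-1}$ initially. We generate this vorticity from a tiny seed by the centrifugal instability. The amplification of seeds is also the basis of \cite{ab,oai}, and our control of the nonlinear terms follows Grenier \cite{gre}.

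Two observations make this possible at the axis. First, we give each tube a weak swirl with a thin steep drop. Short waves then grow rapidly. Once the stretching has made their wavelength comparable to the radius, they ignore the swirl, including its stable inner part, and induce an explicit strain on the axis. Second, we let the total stretching exceed $|t|^{-1}$ by a power of $\log|t|^{-1}$. This makes the initial swirls summable, and still leaves each tube unstable for long enough.

The paper is organized as follows. Section 2 contains the main step, Theorem \ref{tube}, which constructs one tube in a given axial strain. In Section 3 we insert these tubes one after another and prove Theorem \ref{thm1}. Section 4 contains the proof of Theorem \ref{thm2}. In Appendix A we prove an approximation lemma for the strain induced by a thin tube. In Appendix B we prove the iteration lemma which keeps the strain in a fixed class.

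\section{A swirling tube in an axial strain}

Let $I=[-1,0]$ and $H^\infty=\bigcap_mH^m(\R^3)$. We call a field $w$ \emph{symmetric} if it is axisymmetric, $w^r$ and $w^\theta$ are even in $x_3$, $w^3$ is odd in $x_3$, and $w^\theta$ vanishes for small $r$. For $M\ge4$ and $0<\tau\le1$ set
\[
\ell(s)=\Big(1+\frac sM\Big)^M,\quad s(t)=\log\frac{1+\tau}{|t|+\tau},\quad S=s(0),\quad u(t)=1+\frac{|t|}{\tau}=e^{S-s(t)}.
\]
Given $a\in C^1(I)$, let $Y(t)=\exp\int_{-1}^ta$. We say that $a$ is \emph{$(N,M,\tau)$-admissible} if
\begin{equation}\label{adm}
N^{-1}\le(|t|+\tau)a(t)\le N,\qquad N^{-1}\le\frac{Y(t)}{e^{s(t)}\ell(s(t))}\le N\qquad\text{on }I.
\end{equation}
Since $0\le(\log\ell)'\le1$, this implies
\begin{equation}\label{Yu}
N^{-1}e^{s}\le Y\le Ne^{2s},\qquad N^{-3}u^{3/2}\le\big(Y(0)/Y\big)^{3/2}\le N^3u^3.
\end{equation}
Perturbations of the axial strain $V=a(t)(-x_1/2,-x_2/2,x_3)$ satisfy
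\begin{equation}\label{pert}
\partial_tw+(V+w)\cdot\nabla w+w\cdot\nabla V+\nabla p=0,\qquad\nabla\cdot w=0.
\end{equation}

\begin{thm}\label{tube}
Let $N\ge1$ and $0<\var_0<1$. There are $M\ge4$, $S_*\ge1$, $\delta_1,\delta_2\in(0,1]$ and $c,C>0$ such that the following holds. Let $a$ be $(N,M,\tau)$-admissible. Put $\delta=\delta_1$ if $S<S_*$, and $\delta=\delta_2$ if $S\ge S_*$. Then \eqref{pert} has a symmetric solution $w\in C(I;H^\infty)$ with $w(-1)\in C_c^\infty$ and
\begin{equation}\label{out}
\big|\partial_3w_3(0,t)-\delta\tau^{-1}u^{-2}\big|\le\var_0\delta\big(\tau^{-1}u^{-3/2}+S^{-2}\big)\qquad\text{on }I.
\end{equation}
If $S\ge S_*$, then in addition
\begin{align}
&\|w(-1)\|_{H^3}\le CS^{-3},\qquad\|\nabla w(t)\|_{L^\infty}\le C(|t|+\tau)^{-1}\quad\text{on }I,\label{w1}\\
&\|\nabla w(t)\|_{L^\infty}\le CS^{-3}|t|^{-2}\quad\text{if }|t|\ge\tau^{1/2},\label{w2}\\
&w^\theta/r\ge c/\tau\quad\text{at the point }(0.95\,Y(t)^{-1/2},0,0),\ \text{ if }|t|\le\tau.\label{w3}
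\end{align}
\end{thm}

We choose the parameters in the order $M,E,\var,d,\delta_2,S_*,\delta_1$. Until the last step of the proof we assume $S\ge S_*\ge M$. Constants may depend on $N,\var_0,M,E,\var,d$, but never on $a$, $\tau$ or $\delta$.

\medskip
{\bf The growth rate.} Let $\eta=1/200$, define $t_1$ by $s(t_1)=(1-\eta)S$, and put
\[
\sigma(t)=\frac E\tau\,\frac{Y(t)}{Y(0)},\qquad\Theta(t)=\int_t^0\sigma.
\]
By \eqref{adm} we have $N^{-2}\le(|t|+\tau)\sigma\,\ell(S)/(E\ell(s))\le N^2$. Also $ds=dt/(|t|+\tau)$ and $\int_0^{(1-\eta)S}\ell\le(1-\eta/2)^M\int_0^S\ell$. Hence we can fix $M=M(N)$ such that
\begin{equation}\label{P1}
\int_{-1}^{t_1}\sigma\le\tfrac14\Theta(t_1).
\end{equation}
Since $\ell(s)\ge(1-\eta)^M\ell(S)$ on $[t_1,0]$, we can next fix $E$ large and then $\var\in(0,1/10)$ small, so that
\begin{equation}\label{P2}
\sigma\ge100a\ \text{ on }[t_1,0],\qquad\Theta(t_1)\ge32S,\qquad\var\Theta(t_1)\le S/20.
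\end{equation}
Moreover, with $f=\sigma(-1)$,
\begin{equation}\label{P3}
\sigma=fY\le Ca,\qquad\Theta(-1)\le CS,\qquad f\le CS^{-4}.
\end{equation}

{\bf Transformation of the equations.} For a constant $\Lambda\ge1$ let
\[
y=(Y^{1/2}x_1,Y^{1/2}x_2,\Lambda Y^{-1}x_3),\quad\rho=(y_1^2+y_2^2)^{1/2},\quad\lambda=\Lambda Y^{-3/2},
\]
and $\nabla_\lambda=(\partial_1,\partial_2,\lambda\partial_3)$, so that $\nabla_x=Y^{1/2}\nabla_\lambda$. We use two choices:
\[
\text{(I)}\ \ \Lambda=1,\ \text{where }\lambda\le1;\qquad\quad\text{(II)}\ \ \Lambda=Y(0)^{3/2},\ \text{where }\lambda\ge1.
\]
Write $w=Y^{-1/2}(b+\sigma G\rho^{-1}e_\theta)$ with $b=b^re_r+b^3e_3$. Then \eqref{pert} becomes the Boussinesq type system
\begin{equation}\label{sys}
\begin{cases}
\partial_tG+b\cdot\nabla_\lambda G=0,\qquad\nabla_\lambda\cdot b=0,\\
\partial_tb+b\cdot\nabla_\lambda b+aDb+\nabla_\lambda\Pi=\sigma^2G^2F,
\end{cases}
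\end{equation}
with $D=\operatorname{diag}(-1,-1,\frac12)$ and $F=\rho^{-3}e_r$. We replace $F$ by a smooth field which equals $\rho^{-3}e_r$ for $0.8\le\rho\le1.2$ and vanishes for small and large $\rho$. We shall check that $G$ stays supported in this range. By the usual energy method, \eqref{sys} is locally solvable in $H^\infty$ in both time directions, for as long as the $H^3$ norm stays finite.

The function $\varpi=(\lambda\partial_3b^r-\partial_\rho b^3)/\rho$ satisfies
\begin{equation}\label{vort}
\partial_t\varpi+\tfrac a2\varpi+b\cdot\nabla_\lambda\varpi=\sigma^2\rho^{-4}\lambda\partial_3(G^2).
\end{equation}
It determines $b$ through
\begin{equation}\label{stream}
b^r=-\rho\lambda\partial_3\psi,\quad b^3=2\psi+\rho\partial_\rho\psi,\quad-(\partial_\rho^2+3\rho^{-1}\partial_\rho+\lambda^2\partial_3^2)\psi=\varpi.
\end{equation}
Let $\mathcal A=\{0.9\le\rho\le1.1\}$. If $\varpi$ is supported in $\mathcal A$, then uniformly in $\lambda$
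\begin{equation}\label{BS}
\|b\|_{H^m}\le C_m\|\varpi\|_{H^m},\qquad\|b^r\|_{H^m(\mathcal A)}\le C_m\lambda\|\varpi\|_{H^{m+1}}.
\end{equation}
Indeed, $b$ is the orthogonal projection of $e_3\int_\rho^\infty\varpi\rho'd\rho'$ onto the kernel of $\nabla_\lambda\cdot$, and $\rho b^r=-\lambda\int_0^\rho\partial_3b^3\rho'd\rho'$.

\medskip
{\bf The profile.} Fix smooth cut-off functions with values in $[0,1]$: $\chi_1\in C_c^\infty(0,1)$ equal to $1$ on $[\frac14,\frac34]$, $\chi_2\in C_c^\infty(0.9,1.1)$ equal to $1$ on $[0.95,1.05]$, and an even $\chi\in C_c^\infty(\R)$ with $\chi(0)=1$. For $0<d\ll\var$ put $g_0=(d/\var)^{1/2}$ and
\[
P_1(\rho)=\chi_1\Big(\frac{\rho-1}d\Big),\quad\bar G=\chi_2\Big(g_0^2-\int_0^\rho P_1\rho'^3d\rho'\Big)^{1/2},\quad G_0=\bar G(\rho)\chi(y_3/\Lambda).
\]
Then $P:=-\rho^{-3}(\bar G^2)'=P_1+P_2$, where $P_2$ vanishes on $[0.95,1.05]$ and $|P_2|\le Cd/\var$ with an absolute constant. In particular $|P|\le1$.

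We write $\tn{(b,G)}_m=\|b\|_{H^m}+\sigma\|G\|_{H^m}$. An \emph{approximate solution with residual $\mathbf r=(r_b,r_G)$} is a pair which satisfies \eqref{sys} with $r_b$ and $r_G$ added to the right-hand sides of the equations for $b$ and $G$. The first lemma says that near the tube nothing grows faster than at the rate $\sigma$, up to small errors.

\begin{lem}\label{stab}
Let $d$ be small. Let $(b^a,G^a)$ be an approximate solution and $(b,G)$ a solution of \eqref{sys}. There is a quantity $Z(t)$ with $C^{-1}Z\le\tn{(b-b^a,G-G^a)}_3\le CZ$ and
\[
|Z'|\le\big\{(1+\var)\sigma+2a+C(1+\lambda)(A+Z)\big\}Z+C\tn{\mathbf r}_3,
\]
where $A=\|b^a\|_{W^{4,\infty}}+\sigma\|G^a-G_0\|_{W^{4,\infty}}$.
\end{lem}

{\bf Proof}: The differences $e=b-b^a$ and $\gamma=G-G^a$ satisfy
\begin{align*}
&\partial_t\gamma+b\cdot\nabla_\lambda\gamma+e\cdot\nabla_\lambda G^a=-r_G,\\
&\partial_te+b\cdot\nabla_\lambda e+e\cdot\nabla_\lambda b^a+aDe+\nabla_\lambda\Pi'=\sigma^2(2G^a\gamma+\gamma^2)F-r_b.
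\end{align*}
For $0<\nu\le1$ let
\[
Z^2=\sum_{|\alpha|\le3}\nu^{2|\alpha|}\big(\|\partial^\alpha e\|_{L^2}^2+4g_0^2\sigma^2\|\partial^\alpha\gamma\|_{L^2}^2\big).
\]
In $\frac12(Z^2)'$ the pressure drops out. The matrix $aD$ and the derivative $\sigma'=a\sigma$ contribute at most $2aZ^2$. The standard commutator estimates bound the transport terms, the quadratic terms and the terms containing $b^a$ or $G^a-G_0$ by $C(1+\lambda)(A+Z)Z^2$.

There remain $e\cdot\nabla_\lambda G_0$ and $2\sigma^2G_0\gamma F$. The functions $G_0$ and $\lambda\partial_3G_0=Y^{-3/2}\bar G\chi'$ have derivatives bounded uniformly in $\Lambda$ and $t$. So the terms in which a derivative falls on a coefficient contribute at most $C\nu\sigma Z^2$, with $C$ independent of $\nu$. The others contribute at most $\sigma Z^2$ times
\[
\sup_\rho\Big(\frac{\bar G}{2g_0\rho^3}+g_0|\bar G'|\Big)+g_0^2\|\chi'\|_{L^\infty}.
\]
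For $1\le\rho\le1+d$ we have $(1-2\var)g_0^2\le\bar G^2\le g_0^2$ and $|\bar G'|\le\rho^3/(2\bar G)$. There the bracket is at most $1+0.6\var+O(d)$. Elsewhere it is at most $0.7+O(d/\var)$. We conclude by taking first $d$ and then $\nu$ small. \eop

\medskip
A tube of finite length is not stationary. The stretching makes it slender, however, and it can be corrected to any order.

\begin{lem}\label{ring}
In the coordinates {\rm(I)}, for every $n$ there is an approximate solution $(b_\circ,G_\circ)$ on $I$, with the parities of a symmetric field and with $G_\circ$ supported in $\mathcal A$, such that
\[
Y^{1/2}\|b_\circ\|_{H^6}+Y^2\|G_\circ-G_0\|_{H^6}+Y^n\tn{\mathbf r_\circ}_3\le C_nS^{-3}.
\]
\end{lem}

{\bf Proof}: Put $\Omega=Y^{1/2}\varpi$ and $\kappa=S^{-3}$. By \eqref{BS}, $b\cdot\nabla_\lambda=Y^{-2}U[\Omega]\cdot\nabla$, where $U$ is linear and $\|U[\Omega]\|_{H^m(\mathcal A)}\le C_m\|\Omega\|_{H^{m+1}}$. Equation \eqref{vort} reads
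\[
\partial_t\Omega+Y^{-2}U[\Omega]\cdot\nabla\Omega=f\sigma\rho^{-4}\partial_3(G^2).
\]
Starting from $G_0$ and $\Omega_0=0$, we iterate backward in time:
\begin{align*}
G_{l+1}(t)&=G_0+\int_t^0Y^{-2}U[\Omega_l]\cdot\nabla G_l,\\
\Omega_{l+1}(t)&=\int_t^0\Big(Y^{-2}U[\Omega_l]\cdot\nabla\Omega_l-f\sigma\rho^{-4}\partial_3(G_l^2)\Big).
\end{align*}
All iterates are smooth and supported in $\mathcal A$. The function $Y$ is increasing, and $\int_If\sigma\le C\kappa$ by \eqref{P3}. Induction on $l$ therefore gives, for all $m$,
\[
\|\Omega_{l+1}-\Omega_l\|_{H^m}\le C_{l,m}\kappa Y^{-l},\qquad\|G_{l+1}-G_l\|_{H^m}\le C_{l,m}\kappa Y^{-l-1},
\]
and $G_1=G_0$. Hence $\|\Omega_l\|_{H^m}+Y^2\|G_l-G_0\|_{H^m}\le C_{l,m}\kappa$. Since $\sigma\le CY$, the pair $(G_l,\Omega_l)$ solves the two scalar equations up to errors $O(\kappa Y^{1-l})$ in $H^3$, supported in $\mathcal A$. Take $l=n+2$, and recover $b_\circ$ and $r_b$ from their curls by \eqref{stream} and \eqref{BS}. \eop

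\medskip
The next lemma constructs the growing wave. It solves the linearization of \eqref{sys} at the infinite tube $(0,\bar G)$:
\begin{equation}\label{lin}
\partial_t\hat G+\hat b^r\bar G'=0,\qquad\partial_t\hat b+aD\hat b+\nabla_\lambda\hat\Pi=2\sigma^2\bar G\hat GF,\qquad\nabla_\lambda\cdot\hat b=0.
\end{equation}

\begin{lem}\label{wave}
Let $d$ be small and then $S_*$ large. In the coordinates {\rm(II)}, system \eqref{lin} has an $H^\infty$ solution on $[t_1,0]$, with the parities of a symmetric field and with $\hat G$ supported in $\mathcal A$, such that
\begin{align}
&\tn{(\hat b,\hat G)}_6+S^{-1}\big(\|y_3\hat b^r\|_{H^3(\mathcal A)}+\sigma\|y_3\hat G\|_{H^3}\big)\le C\tau^{-1}\lambda^7e^{-\Theta},\label{wave1}\\
&\big|\tau\lambda\,\partial_3\hat b^3(0,t)-u^{-2}\big|\le\tfrac14\var_0u^{-3/2}.\label{wave2}
\end{align}
\end{lem}

{\bf Proof}: \emph{Step 1: modes.} Let $g$ be given by Lemma \ref{approx}. It belongs to a finite set depending only on $N$ and $\var_0$. For $\beta\in\operatorname{supp}g$ put $k=\beta\lambda$, and let $Q_k=k^2(k^2-\Delta)^{-1}$ act on radial functions in $\R^4$. Note that $(\sigma k)'=-\frac a2\sigma k$. By \eqref{vort} and \eqref{stream}, the pair
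\[
\hat G=\rho\bar G'\xi(\rho,t)\cos\beta y_3,\qquad\hat\varpi=\sigma k\,\zeta(\rho,t)\sin\beta y_3
\]
solves \eqref{lin} provided that
\begin{equation}\label{mode}
\partial_t\xi=\sigma Q_k\zeta,\qquad\partial_t\zeta=\sigma P\xi.
\end{equation}
The operator $Q_k$ preserves positivity and is a contraction in $L^\infty$. Its kernel with respect to $\rho'^3d\rho'$ is $k^2I_1(k\min(\rho,\rho'))K_1(k\max(\rho,\rho'))/(\rho\rho')$, where $I_1,K_1$ are the modified Bessel functions. Write $\|\zeta\|_1=\int|\zeta|\rho^3d\rho$. For $\zeta$ supported in $[0.9,1.1]$ and $\rho$ in this interval,
\begin{equation}\label{ker}
|Q_k\zeta(\rho)|\le Ck\,e^{-k\operatorname{dist}(\rho,\operatorname{supp}\zeta)}\|\zeta\|_1.
\end{equation}
The strain induced by the mode at the origin is
\begin{equation}\label{strain}
\lambda\partial_3\hat b^3(0,t)=2\sigma Q_k\zeta(0)=\frac E\tau\beta^{2/3}k^{7/3}\int K_1(k\rho)\zeta\,\rho^2d\rho,
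\end{equation}
because $\sigma=E\tau^{-1}\lambda^{-2/3}$.

In Steps 2 and 3 the constants do not depend on $d$. Let $L=\log(1/d)$ and define $t_2$ by $\lambda(t_2)=1/d$. For large $S$ we have $t_2>t_1$. By \eqref{P2} and \eqref{P3}, $\sigma\,dt$ is comparable to $|d\log\lambda|$ on $[t_1,0]$.

\emph{Step 2: growth on $[t_1,t_2]$.} Let $\phi_0(x)=\exp(-1/((x-\frac14)(\frac34-x)))$ on $(\frac14,\frac34)$, extended by zero, and let $\phi(\rho)=\phi_0((\rho-1)/d)$. Since $-\phi_0''+|\phi_0'|\le C\phi_0$, we have $-\Delta\phi\le Cd^{-2}\phi$. Consequently
\[
Q_k\phi\ge\vartheta\phi,\qquad\vartheta=\frac{k^2}{k^2+Cd^{-2}}.
\]
Put $\mathcal M(t)=e^{\Theta(t_2)-\Theta(t)}$ and solve \eqref{mode} with $\xi(t_1)=\zeta(t_1)=\mathcal M(t_1)\phi$. Let $(\xi^+,\zeta^+)$ be the solution with the same data and with $P_1$ in place of $P$. Since $|P|\le1$,
\begin{equation}\label{sup}
|\xi|,\ |\zeta|,\ \xi^+,\ \zeta^+\le\mathcal M(t)\qquad\text{on }[t_1,0].
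\end{equation}
The system with $P_1$ preserves order. Thus $\xi^+$ and $\zeta^+$ are nonnegative and increase in time, and $\zeta^+$ is supported in $[1,1+d]$. As $P_1\phi=\phi$, the pair with both components equal to $\mathcal M(t_1)\phi\exp\int_{t_1}^t\sigma\vartheta$ is a subsolution. Moreover
\[
\int_{t_1}^{t_2}\sigma(1-\vartheta)\le C\int_{t_1}^{t_2}\sigma(\lambda d)^{-2}\le C.
\]
It follows that
\begin{equation}\label{low}
\xi^+\ge c\phi\qquad\text{on }[t_2,0].
\end{equation}
The support of $P_2$ has distance at least $1/25$ from $[1,1+d]$. On this support, \eqref{ker} and \eqref{sup} give $\xi^+\le Cd\,e^{-k/30}\mathcal M$. The difference $(\xi-\xi^+,\zeta-\zeta^+)$ solves \eqref{mode} with the additional source $\sigma P_2\xi^+$. Duhamel's formula gives
\begin{equation}\label{diff}
|\xi-\xi^+|+|\zeta-\zeta^+|\le Cd^2\qquad\text{on }[t_1,t_2].
\end{equation}

\emph{Step 3: the interval $[t_2,0]$.} Use $z=\log(1/(\lambda d))\in[0,L]$ as the time variable. For any solution of \eqref{mode} with $\zeta$ supported in $[0.9,1.1]$, put $X_1=\sup_{[0.9,1.1]}|\xi|$ and $X_2=\|\zeta\|_1/d$. By \eqref{ker} and $\|P\|_1\le Cd$,
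\[
X_1'\le Ce^{-z}X_2,\qquad X_2'\le CX_1.
\]
Hence $X_1+e^{-z/2}X_2$ grows at most by a constant factor. So on any subinterval, $X_1$ and $X_2/L$ are bounded by a constant times the initial value of $X_1+X_2$. The same is true with $P_1$ in place of $P$.

Thus $\xi^+\le C$ and $\|\zeta^+\|_1\le CdL$, and \eqref{ker} gives $\xi^+\le CdL^2$ on the support of $P_2$. By \eqref{diff} and Duhamel's formula, $X_1+X_2\le CdL^4$ for the difference of the two solutions. In particular
\[
\|\zeta(0)-\zeta^+(0)\|_1\le Cd^2L^4,\qquad\|\zeta(t)-\zeta(0)\|_1\le Cd\log\lambda(t)\quad\text{on }[t_2,0].
\]
By \eqref{low}, $\zeta^+(0)\ge cL\phi$. For small $d$ we obtain
\[
m(\beta):=\int\zeta(\rho,0)\rho^3d\rho\ge cdL.
\]
On $[0.9,1.1]$ the function $K_1(k\rho)/\rho$ and its $\rho$-derivative are bounded by $Ce^{-k/2}$. Since $\zeta^+$ is supported in $[1,1+d]$, these estimates yield
\begin{equation}\label{J}
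\Big|\frac1{m(\beta)}\int K_1(k\rho)\zeta(\rho,t)\rho^2d\rho-K_1(k)\Big|\le C\,\frac{1+\log\lambda}{L}\,e^{-k/2}
\end{equation}
on $[t_2,0]$. On $[t_1,t_2]$ we have $\log\lambda\ge L$ and $\|\zeta\|_1\le Cd$, so \eqref{J} holds there too.

\emph{Step 4: superposition.} We integrate the modes in $\beta$ against $g(\beta)/(E\beta^{2/3}m(\beta))$. Let $h(k)=k^{7/3}K_1(k)$. By \eqref{strain} and \eqref{J},
\[
\Big|\tau\lambda\partial_3\hat b^3(0,t)-\int g(\beta)h(\beta\lambda)d\beta\Big|\le\frac C{L\lambda}\le\frac CL\,u^{-3/2}.
\]
Together with Lemma \ref{approx} this gives \eqref{wave2} for small $d$. We now fix $d$, and constants may again depend on it.

Since $\Theta(t_2)\le C$, \eqref{sup} gives $|\xi|+|\zeta|\le Ce^{-\Theta}$. The $\beta$-derivatives solve \eqref{mode} with zero data and the source $2\beta^{-1}\sigma Q_k(1-Q_k)\zeta$. Hence they are bounded by $CSe^{-\Theta}$, and $|m'(\beta)|\le CS$.

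Next, $\|Q_k\zeta\|_{H^{l+2}(\R^4)}\le C\lambda^2\|\zeta\|_{H^l(\R^4)}$. By \eqref{P2}, $\int_{t_1}^t\sigma\lambda^le^{-\Theta}\le2\lambda(t)^le^{-\Theta(t)}$ for $l\le6$. Integrating the two equations \eqref{mode} alternately in time, we find
\[
\|\xi\|_{H^l}+\|\zeta\|_{H^l}\le C\lambda^le^{-\Theta},\qquad l=2,4,6.
\]
The $\beta$-derivatives obey the same bounds with an extra factor $S$. Now \eqref{wave1} follows from Plancherel's theorem in $y_3$, \eqref{BS} and $\sigma\le E/\tau$. For the weighted term we also use that $\hat b^r=-\rho\sigma Q_k\zeta\cos\beta y_3$ for each mode. \eop

\medskip
{\bf Proof of Theorem \ref{tube}}: Take $n$ large, depending on $N$, $M$ and $E$. Let $(b,G)$ be the solution of \eqref{sys} which at time $t_1$ equals
\[
(b^a,G^a)=(b_\circ+\delta\hat b,\ G_\circ+\delta\hat G).
\]

\emph{Step 1: forward in time.} We use the coordinates (II). Passing from (I) to (II) does not increase $W^{4,\infty}$ norms, and multiplies $H^3$ norms by at most $\Lambda^{1/2}$. By \eqref{Yu} and \eqref{P2}, on $[t_1,0]$ we have
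\begin{equation}\label{late}
cu^{3/2}\le\lambda\le Ce^{3\eta S},\qquad u\le e^{\eta S},\qquad Y\ge ce^{(1-\eta)S},\qquad e^{-\Theta}\le\lambda^{-66}.
\end{equation}
The residual of $(b^a,G^a)$ is
\begin{align*}
r_G&=r_{G,\circ}+\delta\big[b_\circ\cdot\nabla_\lambda\hat G+\hat b\cdot\nabla_\lambda(G_\circ-\bar G)\big]+\delta^2\hat b\cdot\nabla_\lambda\hat G,\\
r_b&=r_{b,\circ}+\delta\big[b_\circ\cdot\nabla_\lambda\hat b+\hat b\cdot\nabla_\lambda b_\circ-2\sigma^2(G_\circ-\bar G)\hat GF\big]\\
&\qquad+\delta^2\big[\hat b\cdot\nabla_\lambda\hat b-\sigma^2\hat G^2F\big].
\end{align*}
Write $G_\circ-\bar G=(G_\circ-G_0)+\bar G(\chi(y_3/\Lambda)-1)$, and note that $|\chi(y_3/\Lambda)-1|\le C|y_3|/\Lambda$ and $\Lambda^{-1}\le Y^{-1/2}$. Lemmas \ref{ring} and \ref{wave} give
\begin{align*}
\tn{\mathbf r}_3&\le C\Lambda^{1/2}Y^{-n}+C\delta\tau^{-2}SY^{-1/2}\lambda^8e^{-\Theta}+C\delta^2\tau^{-2}\lambda^{15}e^{-2\Theta},\\
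A&\le CY^{-1/2}+C\delta\tau^{-1}\lambda^7e^{-\Theta}.
\end{align*}
Suppose that $Z\le\delta\tau^{-1}e^{-\Theta}$ on $[t_1,t]$. Since $|du|=dt/\tau$, \eqref{late} shows that $\int_{t_1}^t(1+\lambda)(A+Z)\le C$. Also $\exp\int_{t'}^02a\le\lambda(t')^2$. Lemma \ref{stab} therefore gives
\[
Z(t)\le Ce^{-\Theta(t)}\int_{t_1}^0e^{(1+\var)\Theta}\lambda^2\tn{\mathbf r}_3\,dt'.
\]
We estimate the three parts of the integral. The first is at most $Ce^{-S}$ for large $n$, because $\Theta(t_1)\le CS$. By \eqref{P2} and \eqref{late}, the second is at most
\[
C\tau^{-1}S\exp\Big[\Big(\frac1{20}-\frac{1-\eta}2+31\eta\Big)S\Big]\le C\tau^{-1}e^{-S/4}.
\]
The third is at most $C\delta^2\tau^{-1}\int\lambda^{17}e^{-(1-\var)\Theta}du\le C\delta^2\tau^{-1}$. Thus
\begin{equation}\label{fwd}
Z(t)\le C(\delta^2+e^{-S/4})\tau^{-1}e^{-\Theta(t)}.
\end{equation}
For small $\delta$ and then large $S_*$ this improves the assumed bound. Hence the solution exists on $[t_1,0]$ and satisfies \eqref{fwd} there.

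\emph{Step 2: backward in time.} Now we use the coordinates (I) and compare with $(b_\circ,G_\circ)$. The change of coordinates costs at most a factor $Y(0)^{9/2}\le Ce^{9S}$. So \eqref{wave1} gives $Z(t_1)\le Ce^{11S-\Theta(t_1)}$. Here $A\le CS^{-3}$ and $\lambda\le1$. As long as $Z\le1$, Lemma \ref{stab}, \eqref{P1} and $\sigma\le Ca$ give
\[
Z(t)\le Ce^{\Theta(t_1)/2+4S}Z(t_1)+CS^{-3}\int_t^{t_1}Y^{C'-n}dt',
\]
where $C'$ depends only on $N$, $M$ and $E$. By \eqref{P2} the first term is at most $Ce^{-S}$. Taking $n\ge C'$, we find that for large $S_*$ the solution exists on $[-1,t_1]$ and
\begin{equation}\label{bwd}
Z(t)\le CS^{-3}.
\end{equation}

\emph{Step 3: the estimates for $w$.} The bounds above give $\int_I\|b\|_{L^\infty}dt\le C(\delta+S^{-3})$. Since $G(t_1)$ is supported in $\mathcal A$, $G$ stays supported in $\{0.8\le\rho\le1.2\}$. We therefore obtain a symmetric solution $w$ of \eqref{pert}, and
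\[
\nabla_xw=\nabla_\lambda(b+\sigma G\rho^{-1}e_\theta).
\]

On $[-1,t_1]$ we have $\|\nabla w\|_{L^\infty}\le C(fY+S^{-3})$ by \eqref{bwd}, and likewise $\|w(-1)\|_{H^3}\le C(f+S^{-3})$. On $[t_1,0]$ the wave and the error add at most $C\tau^{-1}\lambda^8e^{-\Theta}\le C\tau^{-1}u^{-1}$ to the gradient. With \eqref{Yu} and \eqref{P3} this proves \eqref{w1} and \eqref{w2}. For $|t|\le\tau$ we have $\sigma\ge c/\tau$ and $|G-G_0|\le C(\delta+S^{-3})\le g_0/2$. This gives \eqref{w3}, since $w^\theta/r=\sigma G/\rho^2$.

It remains to consider $\partial_3w_3(0,t)$. On $[t_1,0]$, by Lemma \ref{ring}, \eqref{wave2} and \eqref{fwd},
\[
\big|\partial_3w_3(0,t)-\delta\tau^{-1}u^{-2}\big|\le\Big(\frac{\var_0\delta}4+C\delta^2+Ce^{-S/4}\Big)\tau^{-1}u^{-3/2}+CS^{-3}.
\]
On $[-1,t_1]$ we have $|\partial_3w_3(0,t)|\le CS^{-3}$ and $u^{-2}\le e^{-\eta S/2}u^{-3/2}$. We fix $\delta=\delta_2$ small and then $S_*$ large. This yields \eqref{out} with $\var_0/2$ in place of $\var_0$.

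\emph{Step 4: the case $S<S_*$.} Here no swirl is needed. Take $G=0$, and repeat Steps 1 and 4 of the proof of Lemma \ref{wave} on the whole of $I$, with $P=0$ and $\zeta=\phi$. The left-hand side of \eqref{J} is then $O(de^{-k/2})$, so \eqref{wave2} holds on $I$. The quantities $a$, $\lambda$, $\tau^{-1}$ and $\|\hat b\|_{H^6}$ are bounded in terms of $S_*$. By the energy estimate, the solution with $b(-1)=\delta\hat b(-1)$ exists on $I$ for small $\delta$, and $\|b-\delta\hat b\|_{H^3}\le C(S_*)\delta^2$. A small $\delta=\delta_1$ again gives \eqref{out} with $\var_0/2$.

\emph{Step 5: compact support.} We can approximate $w(-1)$ in $H^3$ by symmetric divergence free fields in $C_c^\infty$. To do so, cut off the swirl in $x_3$, and average a compactly supported approximation of the meridional part over the symmetries. By the $H^3$ energy estimate for differences, the corresponding solutions of \eqref{pert} converge to $w$ in $C(I;H^3)$. A sufficiently close one satisfies \eqref{out}--\eqref{w3}, after a change of $c$ and $C$. \eop

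\section{Proof of Theorem \ref{thm1}}

Let $v\in C(I;H^\infty)$ be a symmetric solution of \eqref{euler}. By symmetry, $v(0,t)=0$ and $\nabla v(0,t)=\nabla V$ with $a=\partial_3v_3(0,t)$. The following lemma inserts a tube at a very small scale.

\begin{lem}\label{glue}
Let $v$ and $a$ be as above. Let $w\in C(I;H^\infty)$ be a symmetric solution of \eqref{pert} with $w(-1)\in C_c^\infty$. For large $R$, the solution $v^R$ of \eqref{euler} with data $v(x,-1)+R^{-1}w(Rx,-1)$ belongs to $C(I;H^\infty)$ and is symmetric. Moreover
\[
w^R(x,t):=R\,(v^R-v)(x/R,t)\to w\quad\text{in }C(I;H^3)\quad\text{as }R\to\infty.
\]
\end{lem}

{\bf Proof}: The field $w^R$ solves \eqref{pert} with $V^R(x,t)=Rv(x/R,t)$ in place of $V$. The gradients $\nabla V^R$ are bounded in $W^{3,\infty}$ uniformly in $R$. Also $|V^R|\le C|x|$, and $V^R\to V$ locally uniformly with all derivatives.

Since $\curl V=0$, the vorticity of $w$ keeps compact support. The Biot-Savart law then gives $|\nabla^lw|\le C_l(1+|x|)^{-2-l}$. By dominated convergence,
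\[
r^R:=(V^R-V)\cdot\nabla w+w\cdot\nabla(V^R-V)\to0\quad\text{in }L^1(I;H^3).
\]
The energy estimate for $e=w^R-w$ reads
\[
\tfrac d{dt}\|e\|_{H^3}\le C(1+\|e\|_{H^3})\|e\|_{H^3}+\|r^R\|_{H^3},
\]
with $C$ independent of $R$, and $e(-1)=0$. Gronwall's lemma and the continuation criterion complete the proof. \eop

\medskip
{\bf Proof of Theorem \ref{thm1}}: In this proof $v^{(j)}$ denotes the $j$-th approximation and $a_j=\partial_3v^{(j)}_3(0,\cdot)$. Take a symmetric field in $C_c^\infty$ without swirl and with positive axial strain at the origin. A small multiple of it generates a solution $v^{(0)}\in C(I;H^\infty)$ with $a_0>0$ on $I$. Let $N$ and $\var_0$ be given by Lemma \ref{iter}, and then $M,S_*,\delta_1,\delta_2$ by Theorem \ref{tube}.

Suppose that $v^{(j)}$ has been constructed and that $a_j$ is $(N,M,\tau_j)$-admissible, with $\tau_j$ and $S_j$ defined as in Lemma \ref{iter}. Theorem \ref{tube} provides a tube $w_j$ with step size $\delta^{(j)}\in\{\delta_1,\delta_2\}$. We insert it by Lemma \ref{glue} with $R=R_j$ and call the result $v^{(j+1)}$. Put $x_j(t)=(0.95R_j^{-1}Y_j(t)^{-1/2},0,0)$, and let $0<r_j\le2^{-j}$ be smaller than all $|x_i(t)|$ with $i<j$, $t\in I$.

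Recall that $H^3\subset C^1$, that $\nabla w_j$ decays at infinity, and that $\nabla v^{(j)}$ is continuous at the origin, uniformly in $t$. Hence we can take $R_j$ so large that, for all $t\in I$, the following hold.
\begin{itemize}
\item[(a)] $a_{j+1}-a_j$ satisfies \eqref{inc}.
\item[(b)] $\|v^{(j+1)}-v^{(j)}\|_{L^2}+\|\nabla(v^{(j+1)}-v^{(j)})-(\nabla w_j)(R_j\cdot)\|_{L^\infty}\le2^{-j}$.
\item[(c)] $|\nabla(v^{(j+1)}-v^{(j)})|\le2^{-j}$ for $|x|\ge r_j$, and the increment of the data is supported in $\{|x|<r_j\}$.
\item[(d)] $\|\nabla v^{(j+1)}\|_{L^\infty}\le\max\{\|\nabla v^{(j)}\|_{L^\infty},\,2a_j+\|\nabla w_j\|_{L^\infty}\}+2^{-j}$.
\item[(e)] $v^{(j)}$ has no swirl at $x_j(t)$.
\end{itemize}
By (a) and Lemma \ref{iter}, $a_{j+1}$ is admissible, and the induction continues. Moreover $S_{j+1}-S_j\ge\min(\delta_1,\delta_2)/6$. Thus $\tau_j\to0$, $\sum S_j^{-3}<\infty$, and $S_j\ge S_*$ for all but finitely many $j$.

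By scaling, $\|R^{-1}w(R\cdot)\|_{B^{5/2}_{2,1}}\le C\|w\|_{H^3}$ for $R\ge1$. So \eqref{w1} shows that $v^{(j)}(-1)$ converges in $B^{5/2}_{2,1}$ to a field $v_0$. By (c), $v_0$ has compact support and is smooth away from the origin.

By (b) and \eqref{w2}, $v^{(j)}$ converges in $C(I;L^2)$, and $\nabla v^{(j)}$ converges uniformly on $\R^3\times[-1,t]$ for each $t<0$. The limit $v$ is a Lipschitz solution of \eqref{euler} with finite energy. By $L^2$ uniqueness and the continuation criterion, it coincides with the $B^{5/2}_{2,1}$ solution, and this solution exists on $[-1,0)$.

Assertion (i) follows from (d), \eqref{adm} and \eqref{w1}. Assertion (iii) follows from (c). Letting $j\to\infty$ in \eqref{adm} gives $\partial_3v_3(0,t)\ge(N|t|)^{-1}$.

Finally, let $|t|$ be small and choose $j$ with $\tau_{j+1}<|t|\le\tau_j$, so that $\tau_j\le e^4|t|$. On the positive $x_1$-axis we have $v^\theta/r=-\partial_2v_1$. Hence \eqref{w3}, (b), (c) and (e) give $v^\theta/r\ge c/\tau_j-C$ at $x_j(t)$. By Stokes' theorem $|v^\theta/r|\le\frac12\|\omega^3\|_{L^\infty}$. This completes the proof of (ii). \eop

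\section{Proof of Theorem \ref{thm2}}

We use the pair $(\omega^\theta/r,\omega^r/r)$, which Chen, Fang and Zhang \cite{cfz} employed for the Navier-Stokes equations. We also use the inequality
\[
\|\nabla(v^r/r)\|_{L^q}\le C_q\|\omega^\theta/r\|_{L^q},\qquad1<q<\infty,
\]
valid for axisymmetric divergence free fields; see \cite{cfz}. Put
\[
X=\|\omega^\theta/r\|_{L^q}+\|\omega^r/r\|_{L^q}\le C\|v\|_{W^{2,q}},\qquad H(t)=\int_{-1}^t\|\tilde\omega\|_{L^\infty}.
\]
Since $|v^\theta/r|\le\frac12\|\tilde\omega\|_{L^\infty}$, equations \eqref{axi} give $X(t)\le X(-1)e^{c_qH(t)}$ with $c_q=1+C_q$.

Every ball of radius $3$ contains a unit ball on which $r\ge1$. Morrey's inequality therefore gives $\|v^r/r\|_{L^\infty}\le C(X+\|v\|_{L^2})$. By \eqref{crit}, $v^r/r\in L^1(-1,0;L^\infty)$. Since $H$ is increasing, \eqref{crit} also implies $H(t)\le C\log(e/|t|)$. From
\[
D_t\frac{v^\theta}r=-2\frac{v^r}r\frac{v^\theta}r,\qquad D_t\omega^\theta=\frac{v^r}r\omega^\theta-2\frac{v^\theta}r\omega^r
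\]
we infer that $v^\theta/r$ is bounded and that $\|\omega^\theta(t)\|_{L^\infty}\le C\log(e/|t|)$.

Let $B=\log(e+\|v\|_{W^{2,q}})$. The field $\tilde v$ is the average of $v$ and its reflection in a meridional plane, and $\curl\tilde v=\omega^\theta e_\theta$. The logarithmic Sobolev inequality thus gives
\[
\|\nabla\tilde v\|_{L^\infty}\le C(1+\|\omega^\theta\|_{L^\infty})B\le C\log(e/|t|)\,B.
\]
Moreover $\|\nabla(v^\theta e_\theta)\|_{L^\infty}\le C\|\tilde\omega\|_{L^\infty}$. The $W^{2,q}$ estimate of \cite{kp} now yields
\[
B(t)\le C+CH(t)+C\int_{-1}^t\log(e/|t'|)B(t')\,dt'.
\]
By Gronwall's lemma $B\le C\log(e/|t|)$, and so $\nabla\tilde v\in L^1(-1,0;L^\infty)$. Since $D_t\tilde\omega=\tilde\omega\cdot\nabla\tilde v$, the field $\tilde\omega$ is bounded. Hence $\nabla v\in L^1(-1,0;L^\infty)$, and the solution continues in $W^{2,q}$. \eop

\appendix
\section{An approximation lemma}

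The proof below is the classical argument for Wiener's Tauberian theorem. Recall that $h(k)=k^{7/3}K_1(k)$.

\begin{lem}\label{approx}
Given $N$ and $\var_0$, there is a finite set $\mathcal G\subset C_c^\infty(0,\infty)$ with the following property. If $a$ is $(N,M,\tau)$-admissible for some $M$ and $\tau$, and $\lambda=(Y(0)/Y)^{3/2}$, then some $g\in\mathcal G$ satisfies
\[
\Big|\int g(\beta)h(\beta\lambda(t))d\beta-u(t)^{-2}\Big|\le\tfrac18\var_0u(t)^{-3/2}\qquad\text{on }I.
\]
\end{lem}

{\bf Proof}: Let $\mathcal X$ be the space of continuous functions $\Phi$ on $[1,\infty)$ with $\lambda\Phi(\lambda)\to0$ at infinity, normed by $\sup\lambda|\Phi|$. We claim that the functions $\int g(\beta)h(\beta\lambda)d\beta$, $g\in C_c^\infty(0,\infty)$, are dense in $\mathcal X$. Otherwise there is a finite signed measure $\mu\ne0$ with $\int\lambda h(\beta\lambda)d\mu(\lambda)=0$ for all $\beta>0$. Multiply by $\beta^{z-1}$, where $\operatorname{Re}z=1$, and integrate in $\beta$. This gives
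\[
2^{z+1/3}\,\Gamma\Big(\frac z2+\frac23\Big)\Gamma\Big(\frac z2+\frac53\Big)\int\lambda^{1-z}d\mu(\lambda)=0.
\]
So the Fourier transform of $\mu$ in the variable $\log\lambda$ vanishes, which is a contradiction.

Put $R=(16/\var_0)^2$. The function $(u^{-2}-R^{-2})_+$ differs from $u^{-2}$ by at most $\frac1{16}\var_0u^{-3/2}$. Regard it as a function of $\lambda\in[1,\lambda(-1)]$. By \eqref{adm} and \eqref{Yu}, it is Lipschitz with a constant depending only on $N$, and it vanishes for $\lambda\ge N^3R^3$. Extend it to $[1,\infty)$ with these properties, enlarging the support by at most $1$. All functions obtained in this way form a precompact subset of $\mathcal X$. Hence finitely many $g$ suffice to approximate each of them in $\mathcal X$ within $\var_0/(16N^3)$. Since $\lambda^{-1}\le N^3u^{-3/2}$, the lemma follows. \eop

\section{Iteration lemma}

\begin{lem}\label{iter}
Let $a_0\in C^1(I)$ be positive. There are $N\ge1$ and $\var_0\in(0,1/50]$, depending only on $a_0$, such that the following holds for every $M\ge4$. Given $a_1,\dots,a_j\in C^1(I)$, put $Y_i(t)=\exp\int_{-1}^ta_i$ and $S_0=\log2$. Define $S_i$ and $\tau_i$ successively by
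\[
e^{S_i}\ell(S_i)=2\ell(S_0)\,Y_i(0)/Y_0(0),\qquad\tau_i=(e^{S_i}-1)^{-1}.
\]
Suppose that for each $i<j$, with some $\delta^{(i)}\in(0,1]$,
\begin{equation}\label{inc}
\Big|a_{i+1}-a_i-\frac{\delta^{(i)}\tau_i}{(|t|+\tau_i)^2}\Big|\le2\var_0\delta^{(i)}\Big(\frac{\tau_i^{1/2}}{(|t|+\tau_i)^{3/2}}+S_i^{-2}\Big)\quad\text{on }I.
\end{equation}
Then $a_j$ is $(N,M,\tau_j)$-admissible. Moreover, for $i<j$, both $S_{i+1}-S_i$ and $\log(\tau_i/\tau_{i+1})$ lie in $[\delta^{(i)}/6,4\delta^{(i)}]$.
\end{lem}

{\bf Proof}: If $S_i\ge S_0$, integration of \eqref{inc} gives $\delta^{(i)}/3\le\log(Y_{i+1}(0)/Y_i(0))\le2\delta^{(i)}$. The derivative of $S+\log\ell(S)$ lies in $[1,2]$. So does that of $\log(e^S-1)$ for $S\ge S_0$. This proves the last assertion by induction.

Sums over $i$ with the weights $\delta^{(i)}$ are therefore comparable to integrals with respect to $d\tau/\tau$, with absolute constants. In particular
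\[
\sum_{i<j}\frac{\delta^{(i)}\tau_i}{(|t|+\tau_i)^2}\asymp\frac1{|t|+\tau_j}-\frac1{|t|+1},\qquad\sum_{i<j}\frac{\delta^{(i)}\tau_i^{1/2}}{(|t|+\tau_i)^{3/2}}\le\frac C{|t|+\tau_j},
\]
and $\sum\delta^{(i)}S_i^{-2}\le C$. Since $a_0$ is bounded above and below, the first condition in \eqref{adm} follows if $\var_0$ is small in terms of $a_0$.

For the second condition, fix $t$ and let $i\le j$ be the largest index with $\tau_i\ge|t|$. Then $\tau_i\asymp|t|+\tau_j$, so $|s(t)-S_i|\le C$, where $s$ is formed with $\tau_j$. We write
\[
\log\frac{Y_j(t)}{Y_i(0)}=-\int_t^0a_i+\sum_{l=i}^{j-1}\int_{-1}^t(a_{l+1}-a_l).
\]
The first term is $O(|t|/\tau_i)=O(1)$. If the sum is not empty, then $\tau_i\le e^4|t|$, and by \eqref{inc} the sum is bounded by
\[
C\sum_{l\ge i}\delta^{(l)}\big((\tau_l/|t|)^{1/2}+S_l^{-2}\big)\le C.
\]
Hence $Y_j(t)\asymp Y_i(0)\asymp e^{S_i}\ell(S_i)\asymp e^{s(t)}\ell(s(t))$. The constants do not depend on $M$, because $0\le(\log\ell)'\le1$. \eop

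\end{document}
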